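# Optimal Sample Bounds for Fourier-Sparse Interpolation

Claude

*Autonomous unpublished manuscript*

## Abstract

A basic task in signal processing is to reconstruct a sum of $k$ complex sinusoids from noisy samples taken in a bounded window. When the frequencies are arbitrary real numbers in $[-F,F]$, with no grid and no gap, the best upper bounds we know of on the number of samples are at least quadratic in $k$, while the lower bound is $\Omega(k\log(F/k))$. The quadratic barrier is the usual product of *total sensitivity* and *dimension*. We remove it by a leverage score analysis of a continuum of translation-invariant subspaces, in the spirit of the bounds of Woodruff and Yasuda for one subspace. We show that $O(k\log(kF/\delta))$ independent samples recover the signal up to a constant times the noise plus $\delta$ times its norm. This is optimal for nonadaptive sampling when $F\ge k^{1.01}$ and $\delta$ is inverse polynomial in $F$. We also determine the sensitivity of every point of the window up to a constant factor, preserve the norms of all such signals with one sample of nearly linear size, and give a reconstruction algorithm that runs in nearly linear time.

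## 1 Introduction

Many signals are well described by a few oscillations of unknown frequency. Such a signal can usually be observed only for a limited time, and each observation has a cost. One therefore wants to reconstruct it from as few samples as possible.

If the frequencies lie on a grid, this is the sparse Fourier transform problem, for which $O(k\log F)$ samples suffice [IK14]. If they are off the grid but well separated, they can be estimated one by one [Moi15, PS15]. Without separation, the frequencies cannot be identified in the presence of noise, because nearby sinusoids can cancel to very high order. Chen, Kane, Price and Song [CKPS16] showed that the *signal* can still be recovered, and this is the problem we study.

**Fourier-Sparse Interpolation.** We scale the window to $[0,1]$, so that $F$ stands for the product of bandwidth and duration. Write $e_\lambda(t)=e^{i\lambda t}$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L_2[0,1]$.

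**Definition 1.1 (Fourier-sparse signals).** For finite $\Lambda\subset\mathbb R$, let $V_\Lambda=\operatorname{span}\{e_\lambda:\lambda\in\Lambda\}$. Let $\mathcal F_k$ be the union of the $V_\Lambda$ with $|\Lambda|\le k$. Let $\mathcal F_{k,F}$ be the union of those that also have $\Lambda\subset[-F,F]$.

An algorithm may evaluate $x=f^*+g$ at points of $[0,1]$. Here $f^*\in\mathcal F_{k,F}$, and the noise $g$ is an arbitrary square-integrable function fixed in advance. The goal is to output $\hat f$ with

$$\|\hat f-f^*\|\le O(1)\,\|g\|+\delta\|f^*\|. \tag{1}$$

Throughout, $F\ge2$ and $0<\varepsilon,\delta<1/2$. The letters $C,c$ denote positive absolute constants that may change from line to line.

**Sensitivity Sampling.** A Fourier-sparse signal can concentrate near an end of the window, so uniform sampling is wasteful. The sensitivity framework [LS10, FL11] measures this effect.

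**Definition 1.2 (Sensitivities).** The sensitivity of $t\in[0,1]$ and the total sensitivity are
$$\sigma_k(t)=\sup_{0\ne f\in\mathcal F_k}\frac{|f(t)|^2}{\|f\|^2},\qquad \mathfrak S_k=\int_0^1\sigma_k(t)\,dt .$$

It is known that $\sigma_k(t)=O(k/\min(t,1-t))$ and $\sigma_k(t)=O(k^2)$, which give $\mathfrak S_k=O(k\log k)$ [BE00, Kós08, Erd17, EMM20]. About $\mathfrak S_k$ samples preserve the norm of one signal. A union bound multiplies this by the logarithm of the size of a net, which is at least of order $k$. That route cannot give fewer than $k^2$ samples.

**Question 1.3.** *How many samples does Fourier-sparse interpolation require without a frequency gap? Is the answer the same as on a grid?*

### 1.1 Our Contributions

We show that arbitrary real frequencies cost no more samples than frequencies on a grid. One sampling distribution works for all $k$ and $F$.

**Definition 1.4 (Sampling density).** Let $p$ be the probability density on $[0,1]$ proportional to $\min(t,1-t)^{-3/4}$. A *batch* $T$ is a sequence of independent draws from $p$, and
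$$\|v\|_T^2=\frac1{|T|}\sum_{t\in T}\frac{|v(t)|^2}{p(t)} .$$

**Theorem 1.5 (Restatement of Theorems D.1 and D.2).** There is an algorithm that evaluates $x$ on a batch of size
$$O\!\left(k\log\frac{kF}{\delta}+\frac{k}{\varepsilon^2}\log\frac{kF}{\varepsilon}\right)$$
and, with probability at least $9/10$, outputs $\hat f\in\mathcal F_{k,F}$ with $\|x-\hat f\|\le(1+\varepsilon)\|g\|+\delta\|f^*\|$. In particular, (1) holds with constant $2+\varepsilon$.

The channel capacity argument of [PW11] gives the following lower bound. We include a proof for the continuous model.

**Theorem 1.6.** Fix $A\ge1$ and let $F\ge Ck$. Suppose an algorithm chooses its sample points before seeing any values, and achieves $\|\hat f-f^*\|\le A\|g\|+\|f^*\|/8$ with probability $2/3$. Then it uses $\Omega_A(k\log(F/k))$ samples.

Thus the nonadaptive sample complexity is $\Theta(k\log F)$ when $F\ge k^{1.01}$ is large and $F^{-O(1)}\le\delta\le1/8$.

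To avoid losing logarithmic factors at the ends of the window, we need the exact order of the sensitivities.

**Theorem 1.7.** For all $k\ge1$ and $t\in[0,1]$,
$$\sigma_k(t)\le C\min\left\{\frac{k}{\sqrt{t(1-t)}},\ k^2\right\}.$$
In particular, $\mathfrak S_k=O(k)$ and $\sigma_k(t)\le Ck\,p(t)$.

Polynomials of degree less than $k$ are limits of signals in $\mathcal F_k$. Classical estimates for Legendre polynomials therefore show that this is tight at every $t$.

**Comparison to Earlier Interpolation Bounds.** The algorithm of [CKPS16] uses $\operatorname{poly}(k,\log(1/\delta))\log F$ samples. Chen and Price [CP19] brought sensitivity sampling to the problem and obtained $O(k^4\log^3k+k^2\log^2k\log F)$ samples with an exhaustive search. Song, Sun, Weinstein and Zhang [SSWZ23] obtained $\tilde O(k^4)$ samples in polynomial time. Here $\tilde O$ hides powers of $\log(kF/\delta)$. The strongest bounds we know of are those of [CCSW26]: $\tilde O(k^2)$ samples with an exhaustive search, and $\tilde O(k^{3.75})$ in polynomial time. The latter improves to $\tilde O(k^3)$ given an extrapolation estimate of the kind proved in [Zha26].¹

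**Other Sampling Guarantees.** Theorem 1.5 concerns one signal at a time. For one more logarithmic factor, a single batch preserves all signals.

**Theorem 1.8.** Let $L=\log(kF/\varepsilon)$, and let $T$ be a batch of size at least
$$C\varepsilon^{-2}\log(1/\varepsilon)\cdot kL\log(kL/\varepsilon).$$
With probability at least $9/10$, $\|f\|_T^2=(1\pm\varepsilon)\|f\|^2$ for every $f\in\mathcal F_{k,F}$.

The algorithm of Theorem 1.5 searches over $\mathcal F_{k,F}$ and is not efficient. A fast algorithm is possible with polylogarithmically more samples.

**Theorem 1.9.** Let $L=\log(kF/\delta)$. There is an algorithm that uses $O(kL^5)$ samples and $kL^{O(1)}$ arithmetic operations, and satisfies (1) with probability at least $9/10$. Its output consists of $O(L)$ intervals with a sum of $O(kL)$ sinusoids on each.

This output is piecewise. To obtain a single Fourier-sparse signal, one can run the algorithm of [CKPS16] on it, which takes polynomial time and no further samples of $x$.

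¹ The statements and bibliographic details of [CCSW26] and [Zha26] are quoted from memory. No proof below depends on them.

### 1.2 Other Related Work

Sensitivity bounds for $\mathcal F_k$ also underlie universal sampling schemes [AKM+19] and kernel approximation [EMM20]. For frequencies on a grid, Theorem 1.8 is a restricted isometry statement for random Fourier samples. That property was studied in [RV08, Bou14, HR16], and Burstein, Iosevich and Krause [BIK26] recently reduced the number of samples to $O_\varepsilon(k\log k\log(N/k))$ on a grid of size $N$. These arguments start from the inequality $\|c\|_1\le\sqrt k\,\|f\|$ for the coefficient vector $c$ of $f$. Without a gap, $\|c\|_1/\|f\|$ is unbounded already for $k=2$.

## 2 Sampling Error Bounds

This section explains the argument and states the main lemma. Complete proofs are in Appendices A to D.

### 2.1 Prior Approaches

Woodruff and Yasuda [WY23] met the same product of total sensitivity and dimension for $\ell_p$ subspace embeddings. They observed that sampling makes the sensitivities flat, and that a bound on the largest leverage score then controls $\ell_\infty$ covering numbers at every scale. Chaining over these covers replaces the union bound, and the dimension survives only inside logarithms. To obtain the leverage score bound, they use an auxiliary embedding whose existence is all that matters.

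Like them, we seek bounds in terms of leverage scores, and we prove Theorem 1.8 by chaining. Their covering estimates apply to a single subspace, however, and $\mathcal F_{k,F}$ is a union of infinitely many. We need the leverage scores of the individual spaces $V_\Lambda$ to produce one cover for all of them.

### 2.2 Root Leverage Scores Bound Fourier Coefficients

The link is translation invariance. Suppose evaluation at an interior point has squared norm $\tau$ on $V_\Lambda$. It is represented by a kernel of norm $\sqrt\tau$, and the same kernel evaluates every translate of a signal. Locally, then, $f$ is a convolution of two $L_2$ functions, so its Fourier transform has $L_1$ norm $O(\sqrt\tau\|f\|)$. This places all the spaces $V_\Lambda$ in one $\ell_1$ ball.

Lemma B.1 is a coordinatewise form of this observation. At each scale, it bounds the windowed Fourier coefficients of $f\in V_\Lambda$ by
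$$|c_n(f)|\le C\sqrt{\ell_n}\,\sqrt{w_n},\qquad \sum_n w_n\le2\|f\|^2,$$
where $\ell_n$ is an upper bound on a leverage score and does not depend on $f$.

### 2.3 Construction of an Auxiliary Dictionary

We split the window into dyadic pieces that shrink toward its ends. On a piece at distance about $b$ from an end, counting dimensions bounds the sum of the leverage scores by $O(k)$. We improve this to $O(k\sqrt b)$, which is summable over the pieces.

The improvement comes from an auxiliary filter that annihilates $V_\Lambda$. Since the frequencies are real, the filter can be replaced by its minimum-phase version without losing these zeros. The leverage scores are then bounded by the Poisson integral of the filter's attenuation. Attenuations add when filters are composed, so the bounds also add over unions of frequency sets. This yields our main lemma.

**Lemma 2.1 (Auxiliary dictionary).** Let $0<\eta<1/2$. There is an index set $\mathcal A$ of size at most $(kF/\eta)^C$, with functions $\psi_\alpha,\tilde\psi_\alpha$ and costs $\kappa_\alpha\ge1$ for $\alpha\in\mathcal A$, such that the following hold. Write $c_\alpha(v)=\langle v,\psi_\alpha\rangle$ and $\kappa(S)=\sum_{\alpha\in S}\kappa_\alpha$.

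1. *Flatness and stability.* Both $|\psi_\alpha|^2$ and $|\tilde\psi_\alpha|^2$ are at most $C\kappa_\alpha p$. Also $\|c(v)\|_2\le C\|v\|$ for all $v\in L_2[0,1]$, and $\|\sum_\alpha\beta_\alpha\tilde\psi_\alpha\|\le2\|\beta\|_2$ for all $\beta\in\mathbb C^{\mathcal A}$.
2. *Reconstruction.* For $f\in\mathcal F_{2k,F}$ and $t\notin\{0,\frac12,1\}$,
$$\Big|f(t)-\sum_\alpha c_\alpha(f)\tilde\psi_\alpha(t)\Big|\le\eta\sqrt{p(t)}\,\|f\|.$$
3. *Small $\ell_1$ norm.* For $f\in\mathcal F_{2k}$, $\sum_\alpha\sqrt{\kappa_\alpha}\,|c_\alpha(f)|\le C\sqrt k\,\|f\|$.
4. *Additive supports.* Each $\Lambda$ with $|\Lambda|\le k$ has a set $S_\Lambda\subset\mathcal A$ with $\kappa(S_\Lambda)\le Ck/\eta^2$. For any two such $\Lambda,\Lambda'$ and any $f\in V_{\Lambda\cup\Lambda'}$,
$$\sum_{\alpha\notin S_\Lambda\cup S_{\Lambda'}}|c_\alpha(f)|^2\le\eta^2\|f\|^2 .$$

The first three items reduce Theorem 1.8 to chaining over the convex hull of a few bounded functions.

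### 2.4 Sampling with the Optimal Number of Points

To prove Theorem 1.5, we repeatedly estimate the residual and project back onto $\mathcal F_{k,F}$. Locating its large coefficients afresh in every round would multiply $\log F$ by $\log(1/\delta)$.

Item 4 lets us pay for locations only once. Every residual is concentrated on a known set, which comes from the current estimate, and an unknown set, which comes from $f^*$ and never changes. We spend $O(k)$ samples per round and accumulate the normalized energy observed at each coordinate. A coordinate is admitted when its total passes a threshold. The energy missed on the unknown set is then bounded over the whole run, so at least half of the rounds halve our bound on the error.

## 3 Conclusion and Future Directions

For $F\ge k^{1.01}$ and inverse polynomial $\delta$, Fourier-sparse interpolation has nonadaptive sample complexity $\Theta(k\log F)$, with or without a frequency gap. Nearly linear running time is possible with polylogarithmically more samples.

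We leave three questions open. Can the optimal number of samples be attained in polynomial time? Can adaptive sampling do asymptotically better? What is the right bound in higher dimensions? Translation invariance remains available there, but the minimum-phase factorization we use is one-dimensional.

## A Properties of Fourier-Sparse Sensitivities

In this section, $\Lambda$ and $\Lambda'$ are sets of at most $k$ real numbers.

### A.1 Leverage Scores of Frequencies

The following function is familiar from the MUSIC algorithm [Sch86].

**Lemma A.1.** Let $a>0$, let $\Pi$ be the orthogonal projection of $L_2[0,a]$ onto $V_\Lambda$, and set $q(\xi)=a^{-1}\|\Pi e_\xi\|_{L_2[0,a]}^2$ for $\xi\in\mathbb R$. Then
$$0\le q\le1,\qquad q=1\text{ on }\Lambda,\qquad \int_{\mathbb R}q\le\frac{2\pi k}{a},\qquad |q'|\le2a .$$
Moreover, $q(\xi)=\int K(s)e^{i\xi s}ds$ for a bounded function $K$ supported on $[-a,a]$.

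*Proof.* The first two claims hold because $e_\xi$ has norm $\sqrt a$. Its derivative in $\xi$ has norm at most $a\sqrt a$, which gives the bound on $q'$. Let $(\omega_j)$ be an orthonormal basis of $V_\Lambda$ in $L_2[0,a]$, extended by zero. Then
$$q(\xi)=\frac1a\sum_j\Big|\int\omega_j(t)e^{-i\xi t}dt\Big|^2 .$$
Plancherel's theorem gives the integral. Expanding the squares gives $K(s)=a^{-1}\sum_j\int\overline{\omega_j(t+s)}\,\omega_j(t)\,dt$. ∎

### A.2 A Minimum-Phase Annihilating Filter

In this subsection, fix $a=1/6$ and put $u=-\frac12\log(1-q)\ge0$. Let $P_y(\xi)=\frac{y}{\pi(\xi^2+y^2)}$ be the Poisson kernel.

We use Akhiezer's form of the Fejér–Riesz theorem [Boa54, §7.5]. It says that a nonzero entire function of exponential type at most $a$, bounded and nonnegative on $\mathbb R$, equals $|G|^2$ on $\mathbb R$ for some entire $G$ of type at most $a/2$ with no zeros in the open upper half-plane.

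**Lemma A.2.** There is an entire function $H_\Lambda$ such that $|H_\Lambda|^2=1-q$ on $\mathbb R$, $|H_\Lambda(z)|\le e^{|\operatorname{Im}z|/6}$ in the lower half-plane, and
$$U_\Lambda(\xi+iy):=-\log|H_\Lambda(\xi+iy)|=(P_y*u)(\xi)\qquad(y>0).$$
In particular, $H_\Lambda$ vanishes on $\Lambda$, and $|H_\Lambda|\le1$ in the upper half-plane.

*Proof.* By Lemma A.1, the theorem applies to $1-q$. The resulting $G$ has $|G|\le1$ on $\mathbb R$, so $|G(z)|\le e^{a|\operatorname{Im}z|/2}$ by Phragmén–Lindelöf. Hence $H_0(z)=e^{iaz/2}G(z)$ is bounded by $1$ above the real line and by $e^{a|\operatorname{Im}z|}$ below it.

The function $-\log|H_0|$ is nonnegative and harmonic in the upper half-plane. By the Herglotz representation, it is $\gamma y$ plus the Poisson integral of a measure, for some $\gamma\ge0$. Since $H_0$ is analytic across $\mathbb R$, that measure is $u(\xi)\,d\xi$. Take $H_\Lambda(z)=e^{-i\gamma z}H_0(z)$. The extra factor has modulus at most $1$ in the lower half-plane. ∎

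**Lemma A.3 (Total attenuation).** For $y\ge1$,
$$\int_{\mathbb R}\min\{1,U_\Lambda(\xi+iy)\}\,d\xi\le C\min\{k\sqrt y,\ k^2\}.$$

*Proof.* The open set $B=\{q>1/2\}$ has measure at most $Ck$. Outside $B$ we have $u\le q$, so $\int_{B^c}u\le Ck$.

Let $I=(\xi_0,\xi_0+R)$ be a component of $B$, and let $m_I=\int_Iu$. We claim that
$$m_I\le CR(R+1). \tag{2}$$
We have $|H_\Lambda(\xi_0)|^2=1/2$. Apply the sub-mean value inequality to $\log|H_\Lambda|$ on the circle of radius $R$ about $\xi_0$. On its lower half, $\log|H_\Lambda|\le R/6$. Therefore
$$\int_0^\pi U_\Lambda(\xi_0+Re^{i\theta})\,d\theta\le\pi\left(\log2+R/6\right).$$
For $\theta\in[\pi/4,3\pi/4]$, the point $\xi_0+Re^{i\theta}$ has height at least $R/\sqrt2$ and is within $2R$ of every point of $I$. So $U_\Lambda\ge c\,m_I/R$ there. Since $U_\Lambda\ge0$ on the rest of the arc, (2) follows.

The lengths of the components sum to at most $Ck$. Thus (2) gives $\int u\le Ck^2$, which proves the second bound.

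For the first, $\min\{1,\cdot\}$ is subadditive, so the integral is at most
$$\int_{B^c}u+\sum_I\int\min\{1,P_y*(u1_I)\}.$$
A component with $R\le1$ contributes at most $m_I\le CR$. For $R>1$, note that $P_y*(u1_I)\le ym_I/d^2$ at distance $d$ from $I$. The contribution is then at most
$$R+2\int_0^\infty\min\{1,ym_I/s^2\}\,ds=R+4\sqrt{ym_I}\le CR\sqrt y .$$
Summing over the components completes the proof. ∎

**Lemma A.4 (Leverage scores near an endpoint).** For $f\in V_{\Lambda\cup\Lambda'}$, $b>0$ and $\xi\in\mathbb R$,
$$\frac1b\Big|\int_0^bf(t)e^{-i\xi t}dt\Big|^2\le5\min\{1,(U_\Lambda+U_{\Lambda'})(\xi+i/b)\}\int_0^{b+1/3}|f|^2 .$$

*Proof.* Write $v^\vee(z)=\int v(t)e^{izt}dt$. Let $h=b^{-1/2}e_{-\xi}1_{[0,b]}$ and $H=H_\Lambda H_{\Lambda'}$.

The entire function $Hh^\vee$ is square integrable on $\mathbb R$. It is bounded by $\sqrt b$ above the real line and by $\sqrt b\,e^{(b+1/3)|\operatorname{Im}z|}$ below it. By the Paley–Wiener theorem, $Hh^\vee=w^\vee$ for some $w\in L_2[0,b+1/3]$. Since $w^\vee$ vanishes on $\Lambda\cup\Lambda'$, we have $\int fw=0$. So $\int fh=\int f\,(h-\beta w)$ for every scalar $\beta$.

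Choose $\beta=\overline{H(\xi+i/b)}$. For real $s$,
$$|h^\vee(s)|^2\le\min\Big\{b,\frac4{b(s-\xi)^2}\Big\}\le5\pi P_{1/b}(s-\xi).$$
The Poisson integral reproduces the bounded analytic function $H$, and $|H|\le1$ on $\mathbb R$. Plancherel's theorem now gives
$$\int|h-\beta w|^2\le\frac52\int P_{1/b}(s-\xi)\,|1-\beta H(s)|^2ds\le\frac52\,(1-|\beta|^2).$$
With $U=(U_\Lambda+U_{\Lambda'})(\xi+i/b)$, we have $1-|\beta|^2=1-e^{-2U}\le2\min\{1,U\}$. Cauchy–Schwarz finishes the proof. ∎

### A.3 Total Sensitivity

We pass from an average bound to a pointwise one by translation, as in [BE00].

*Proof of Theorem 1.7.* The map $t\mapsto1-t$ preserves $\mathcal F_k$. By this symmetry and the continuity of each signal, it suffices to treat $0<t\le1/2$. Let $b=\min\{t,1/6\}$, so $b\ge t/3$.

Let $(\omega_j)$ be an orthonormal basis of $V_\Lambda$ in $L_2[0,1/2]$, and put $\rho=\sum_j|\omega_j|^2$. Lemma A.4 with $\Lambda'=\emptyset$ bounds the norm of a linear functional on this space. In the basis $(\omega_j)$ it reads
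$$\sum_j\Big|\int_0^b\omega_j(s)e^{-i\xi s}ds\Big|^2\le5b\min\{1,U_\Lambda(\xi+i/b)\}.$$
Integrate over $\xi$. Plancherel's theorem and Lemma A.3 give $\int_0^b\rho\le Cb\min\{k/\sqrt b,k^2\}$. Hence $\rho(s)\le C\min\{k/\sqrt b,k^2\}$ for some $s\in[0,b]$.

For $f\in V_\Lambda$, the translate $f(\cdot+t-s)$ also lies in $V_\Lambda$. Evaluating it at $s$ gives
$$|f(t)|^2\le\rho(s)\int_{t-s}^{t-s+1/2}|f|^2\le\rho(s)\|f\|^2 .\qquad∎$$

We also need a Markov-type inequality. See [Erd17] for earlier inequalities of this kind.

**Lemma A.5.** Every $f\in\mathcal F_{k,F}$ satisfies $\|f'\|\le(F+Ck^2)\|f\|$.

*Proof.* Apply Gram–Schmidt to the functions $e_\lambda$, $\lambda\in\Lambda$. In the resulting basis, differentiation is an upper triangular matrix $D$ with diagonal entries $i\lambda$. Its strictly upper part equals that of $D+D^*$. The quadratic form of $D+D^*$ is $|f(1)|^2-|f(0)|^2$. By Theorem 1.7, $D+D^*$ is therefore a difference of two rank-one matrices of norm at most $Ck^2$. So the strictly upper part has Frobenius norm at most $Ck^2$. ∎

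## B Dictionary Estimates

### B.1 Preliminaries

Let $b$ range over the *scales* $\frac13,\frac16,\frac1{12},\dots$. The intervals $I_b=(3b/4,3b/2]$ partition $(0,1/2]$.

Let $\phi_b=b^{-1}\,1_{[0,b]}*1_{[0,b]}$, the hat function of height $1$ on $[0,2b]$. It is at least $1/2$ on $I_b$. Since $\phi_b(t)\le t/b$ and $\phi_b(t)=0$ for $b\le t/2$, we have $\sum_b\phi_b^2\le C$. For $n\in\mathbb Z$, define
$$\psi_{b,n}=\frac{\phi_b\,e_{\pi n/b}}{\sqrt{2b}},\qquad \tilde\psi_{b,n}=\frac{1_{I_b}\,e_{\pi n/b}}{\phi_b\sqrt{2b}},\qquad\kappa_{b,n}=b^{-1/4}.$$
The numbers $c_{b,n}(f)=\langle f,\psi_{b,n}\rangle$ are the Fourier coefficients of $\phi_bf$ on $[0,2b]$. Finally, set
$$\ell_\Lambda(b,n)=\min\{1,U_\Lambda(\pi n/b+i/b)\}.$$

### B.2 Root Leverage Score Bounds

**Lemma B.1.** Let $|\Lambda|,|\Lambda'|\le k$ and let $b$ be a scale. Then $\sum_n\ell_\Lambda(b,n)\le Ck\sqrt b$. For each $f\in V_{\Lambda\cup\Lambda'}$, there are $w_n\ge0$ with $\sum_nw_n\le2\|f\|^2$ and
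$$|c_{b,n}(f)|^2\le\tfrac52\big(\ell_\Lambda(b,n)+\ell_{\Lambda'}(b,n)\big)\,w_n .$$

*Proof.* Shifting $P_{1/b}$ by at most $\pi/b$ changes it pointwise by at most a constant factor. Hence, by Lemma A.3,
$$\sum_n\ell_\Lambda(b,n)\le Cb\int\min\{1,U_\Lambda(\xi+i/b)\}\,d\xi\le Ck\sqrt b .$$

Next, let $f_n(t)=b^{-1}\int_0^bf(t+s)e^{-i\pi ns/b}ds$. By translation invariance, $f_n\in V_{\Lambda\cup\Lambda'}$. The convolution formula for $\phi_b$ gives
$$c_{b,n}(f)=\frac1{\sqrt{2b}}\int_0^bf_n(t)e^{-i\pi nt/b}dt .$$
Lemma A.4, applied to $f_n$, proves the stated inequality with $w_n=\int_0^{2/3}|f_n|^2$. By Parseval's identity on $[0,2b]$,
$$\sum_n|f_n(t)|^2=\frac2b\int_0^b|f(t+s)|^2ds .$$
Integrating over $t\in[0,2/3]$ and using $b\le1/3$ gives $\sum_nw_n\le2\|f\|^2$. ∎

### B.3 The Auxiliary Dictionary

*Proof of Lemma 2.1.* Take the pairs $(b,n)$ with $b\ge b_0$ and $|n|\le n_0$, for cutoffs chosen below. Add their mirror images under $t\mapsto1-t$. Reflection sends $V_\Lambda$ to $V_{-\Lambda}$, so the two halves are treated in the same way, and we discuss the left half.

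*Item 1.* Both $|\psi_{b,n}|^2$ and $|\tilde\psi_{b,n}|^2$ are at most $2/b$ and are supported on $[0,2b]$, where $p\ge cb^{-3/4}$. This gives flatness. Parseval's identity gives $\sum_{b,n}|c_{b,n}(v)|^2\le\sum_b\|\phi_bv\|^2\le C\|v\|^2$. The last bound holds because the intervals $I_b$ are disjoint and $1/\phi_b\le2$ on $I_b$.

*Item 2.* If $t<1/2$ lies in no retained interval, then $t\le2b_0$ and the sum vanishes at $t$. Theorem 1.7 gives $|f(t)|^2/p(t)\le Ck^2b_0^{3/4}\|f\|^2$, so $b_0=c(\eta/k)^3$ suffices.

Now let $t\in I_b$ with $b\ge b_0$. The function $\phi_bf$ is Lipschitz and vanishes at $0$ and $2b$. By Lemma A.5,
$$\sum_nn^2|c_{b,n}(f)|^2=(b/\pi)^2\|(\phi_bf)'\|^2\le C(F+k^2)^2\|f\|^2 .$$
Its Fourier series therefore converges absolutely, and the error at $t$ is at most
$$\sqrt{2/b}\sum_{|n|>n_0}|c_{b,n}(f)|\le\frac{C(F+k^2)}{\sqrt{b_0n_0}}\,\|f\| .$$
Since $p\ge c$, some $n_0\le(kF/\eta)^C$ suffices.

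*Item 3.* Split the frequencies of $f$ into two sets of size at most $k$. Lemma B.1 and Cauchy–Schwarz give $\sum_n|c_{b,n}(f)|\le C\sqrt k\,b^{1/4}\|f\|$. Multiply by $\sqrt{\kappa_{b,n}}=b^{-1/8}$ and sum over the scales.

*Item 4.* Put $(b,n)$ in $S_\Lambda$ if $\ell_\Lambda(b,n)>c\eta^2b^{1/8}$. At scale $b$ there are at most $Ckb^{3/8}/\eta^2$ such indices, and their cost is at most $Ckb^{1/8}/\eta^2$. By Lemma B.1, the indices at scale $b$ outside $S_\Lambda\cup S_{\Lambda'}$ carry energy at most $10c\eta^2b^{1/8}\|f\|^2$. Both series converge, and we take $c$ small. ∎

## C Bounding a Rademacher Process

As in [WY23], we chain through $\ell_\infty$ approximations and bound each increment using the norm of the vector itself. The grouping of coordinates by magnitude follows [Bou14, HR16]. The use of entropic descent to save a logarithm is due to [BIK26]. We claim no novelty for this lemma, and prove it in the form we need.

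**Lemma C.1.** Let $Y$ be the convex hull of $v_1,\dots,v_N\in[-1,1]^m$, where $N,m\ge2$. For independent uniform signs $\zeta_i$,
$$\mathbb E\sup_{y\in Y}\Big(\Big|\sum_i\zeta_iy_i^2\Big|-\varepsilon\|y\|_2^2\Big)\le C\,\frac{\log(1/\varepsilon)}{\varepsilon}\log N\log m .$$

*Proof.* Fix $y=\sum_l\mu_lv_l$, where $\mu$ is a probability vector.

**Approximations.** Maintain a probability vector $w$, initially uniform, and let $\hat y=\sum_lw_lv_l$. Run phases $j=0,\dots,J=\lceil\log_2m\rceil$ with $\delta_j=2^{-j}$. In phase $j$, while some $i$ and sign $s$ have $s(y_i-\hat y_i)>\delta_j$, multiply each $w_l$ by $\exp(s\delta_jv_l(i))$ and renormalize.

By Hoeffding's lemma, each step lowers $\mathrm{KL}(\mu\|w)$ by at least $\delta_j^2/2$. If phase $j$ has $t_j$ steps, it follows that $\sum_jt_j\delta_j^2\le2\log N$.

Let $y^j$ be the value of $\hat y$ after phase $j$, so $\|y-y^j\|_\infty\le\delta_j$. Record each step by its pair $(i,s)$, and each end of a phase by a marker. Then $y^0,\dots,y^j$ are determined by a word of length $n_j=\sum_{j'\le j}(t_{j'}+1)$ over $2m+1$ letters, and
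$$\sum_j\delta_j^2n_j\le C\log N. \tag{3}$$

**Increments.** Let $j_i$ be the first $j$ with $|y_i^j|\ge2\delta_j$. If it exists, then $j_i\ge1$ and $\delta_{j_i}\le|y_i|\le6\delta_{j_i}$. Otherwise $|y_i|\le3/m$. Put $r=\lceil\log_2(6/\varepsilon)\rceil$, and for $j\le J$ define
$$d_j(i)=\begin{cases}(y_i^j)^2&j=j_i,\\ (y_i^j)^2-(y_i^{j-1})^2&j_i<j\le j_i+r,\\0&\text{otherwise.}\end{cases}$$
The vector $d_j$ is determined by the word of length $n_j$. We have $|d_j(i)|\le C\delta_j|y_i|$, and each $i$ is in the support of at most $r+1$ of the $d_j$. Thus
$$\sum_j\delta_j^{-2}\|d_j\|_2^2\le Cr\|y\|_2^2. \tag{4}$$
Telescoping gives $|y_i^2-\sum_jd_j(i)|\le\frac\varepsilon2y_i^2+9/m$ for every $i$.

**Union bound.** Let $z\ge0$. By Hoeffding's inequality and a union bound over all words, the following holds with probability at least $1-e^{-z}$, for all $y$ and $j$:
$$\Big|\sum_i\zeta_id_j(i)\Big|\le\|d_j\|_2\sqrt{2z+4n_j\log(2m+1)} .$$
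Sum over $j$, and apply Cauchy–Schwarz with (3) and (4). This gives
$$\Big|\sum_i\zeta_iy_i^2\Big|\le\frac\varepsilon2\|y\|_2^2+9+C\|y\|_2\sqrt{r(z+\log N\log m)}\le\varepsilon\|y\|_2^2+\frac{Cr}\varepsilon(z+\log N\log m).$$
Integrating the tail in $z$ completes the proof. ∎

## D Sampling Guarantees

### D.1 Preserving All Signals

*Proof of Theorem 1.8.* Apply Lemma 2.1 with $\eta=\varepsilon$. Let $Y$ be the symmetric convex hull of the real and imaginary parts of the functions $\tilde\psi_\alpha/\sqrt{C\kappa_\alpha p}$. These take values in $[-1,1]$. Let $m=|T|$, and write $E$ and $E_T$ for averages under $p$ and over $T$.

We symmetrize with an offset, as in [LRS15]. By Jensen's inequality, replacing $E$ by $E_{T'}$ for an independent batch $T'$ can only increase the left side below. Exchanging the $i$th points of $T$ and $T'$ preserves $E_T+E_{T'}$, so we may insert random signs. Splitting the two batches and applying Lemma C.1 to each gives
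$$\mathbb E\sup_{y\in Y}\Big(|E_Ty^2-Ey^2|-\varepsilon(E_Ty^2+Ey^2)\Big)\le\frac{C\log(1/\varepsilon)\,L\log m}{\varepsilon m}.$$
The supremum is nonnegative because $0\in Y$. By Markov's inequality and the choice of $m$, it is at most $\varepsilon/k$ with probability at least $9/10$.

Let $f\in\mathcal F_{k,F}$ have norm $1$, and put $v=\sum_\alpha c_\alpha(f)\tilde\psi_\alpha/\sqrt p$. By item 3, the real and imaginary parts of $v$ lie in $C\sqrt k\,Y$. Hence
$$\big|E_T|v|^2-E|v|^2\big|\le\varepsilon\big(E_T|v|^2+E|v|^2\big)+C\varepsilon .$$
By item 2, $|v-f/\sqrt p|\le\varepsilon$ outside three fixed points. It follows that $\|f\|_T^2=1\pm O(\varepsilon)$. Replacing $\varepsilon$ by $c\varepsilon$ proves the theorem. ∎

### D.2 Interpolation with a Constant Factor

For a fixed $f\in\mathcal F_{2k}$, Theorem 1.7 gives $|f|^2/p\le Ck\|f\|^2$. A Chernoff bound then yields
$$\Pr\big\{\tfrac12\|f\|\le\|f\|_T\le2\|f\|\big\}\ge1-2e^{-c|T|/k}. \tag{5}$$

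**Theorem D.1.** From a batch of size $O(k\log(kF/\delta))$, one can find, with probability at least $0.95$, a signal $\hat f\in\mathcal F_{k,F}$ with $\|\hat f-f^*\|\le C\|g\|+\delta\|f^*\|$.

The accumulated scores below resemble those of AdaGrad [DHS11]. Reusing a validation set through one-bit answers is an idea from [BH15].

*Proof.* Let $\gamma\le1/41$ be a small absolute constant, fixed at the end. Until then, the constants $C,c$ do not depend on $\gamma$. Apply Lemma 2.1 with $\eta=\gamma$, and let $s=Ck/\gamma^2$ be its bound on $\kappa(S_\Lambda)$. Set
$$Q=s/\gamma^2,\qquad n=\lceil Q/\gamma^2\rceil,\qquad R=10+\lceil10\log(|\mathcal A|/\delta)\rceil .$$
Draw batches $T_0,\dots,T_R$ of size $n$, and a validation batch $W$ of size $\lceil CkR\rceil$.

**The algorithm.** Start from $f_1=0$ and $\Delta_1=\|x\|_{T_0}$. If $\Delta_1=0$, output $0$. Otherwise do the following for $i=1,\dots,R$, where $\Lambda_i$ is the frequency set of $f_i$.

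1. Let $z_i=(x-f_i)/\Delta_i$. Call the round *regular* if $\|z_i\|_{T_i}\le100$. In a regular round, set
$$\hat c^{\,i}_\alpha=\frac1n\sum_{t\in T_i}\frac{z_i(t)\overline{\psi_\alpha(t)}}{p(t)} .$$
Otherwise set $\hat c^{\,i}=0$.
2. Let $A_i=\{\alpha:\sum_{j\le i}|\hat c^{\,j}_\alpha|^2>\kappa_\alpha R/Q\}$ and $D_i=A_i\cup S_{\Lambda_i}$.
3. Let $v_i=f_i+\Delta_i\sum_{\alpha\in D_i}\hat c^{\,i}_\alpha\tilde\psi_\alpha$. Propose an $f_i^+\in\mathcal F_{k,F}$ whose distance to $v_i$ is within $\gamma\Delta_i$ of the infimum. For definiteness, take the first one in a fixed dense sequence.
4. If $\|x-f_i^+\|_W\le\Delta_i/2$, *accept*: set $f_{i+1}=f_i^+$ and $\Delta_{i+1}=\Delta_i/2$. Otherwise set $f_{i+1}=f_i$ and $\Delta_{i+1}=\Delta_i$.

The output is $f_{R+1}$.

**Validation.** Once $T_0,\dots,T_R$ are fixed, each proposal depends on $W$ only through the earlier decisions. So there are fewer than $2^R$ possible proposals. By (5), a union bound and Markov's inequality, the following hold with probability at least $0.98$:

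- The estimate in (5) holds on $W$ for $f^*-f^+$, for every possible proposal $f^+$.
- The same estimate holds on $T_0$ for $f^*$.
- Both $\|g\|_W$ and $\|g\|_{T_0}$ are at most $20\|g\|$.

On this event, the triangle inequality gives $\Delta_1\le2\|f^*\|+20\|g\|$ and
$$\|f^*-f_i\|\le2\Delta_i+40\|g\|\qquad\text{for all }i. \tag{6}$$
This also settles the case $\Delta_1=0$.

**Estimation errors.** Call round $i$ *active* if $\|z_i\|\le3$. This is determined by $W,T_0,\dots,T_{i-1}$, and we condition on these batches. Let $e^i=\hat c^{\,i}-c(z_i)$ if the round is active and regular, and let $e^i=0$ otherwise.

Fix $\alpha$ and suppose the round is active. Let $X_1,\dots,X_n$ be the real parts of the summands in step 1. By item 1, $\mathbb EX_l^2\le C\kappa_\alpha$, and $\sum_lX_l^2\le Cn\kappa_\alpha$ if the round is regular. The inequality $e^{y-y^2/2}\le1+y+y^2/2$ holds for all real $y$ (compare [BT08]). For every real $\theta$, it gives
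$$\mathbb E\exp\Big(\theta\sum_l(X_l-\mathbb EX_l)-\frac{\theta^2}2\sum_lX_l^2\Big)\le\exp(Cn\kappa_\alpha\theta^2).$$
Restrict the expectation to the event that the round is regular, apply Markov's inequality, and optimize $\theta$. Treating the imaginary parts in the same way, we obtain
$$\Pr\{|e^i_\alpha|>y\}\le4\exp(-cny^2/\kappa_\alpha)\qquad(y>0).$$
Thus $\mathbb E\exp(cn|e^i_\alpha|^2/\kappa_\alpha)\le2$ conditionally on the past, for a smaller $c$.

With probability at least $0.98$, the following three statements hold:
$$\sum_i|e^i_\alpha|^2\le\frac{C\kappa_\alpha R}n\ \text{ for all }\alpha,\qquad\sum_i\sum_{\alpha\in S_{\Lambda_i}}|e^i_\alpha|^2\le\frac{CsR}n, \tag{7}$$
and at most $R/4$ rounds are active but not regular. For the first, multiply the conditional exponential moments and take a union bound, using $R\ge10+\log|\mathcal A|$. The second is Markov's inequality, since $\Lambda_i$ is determined by the past. The third is also Markov's inequality, since an active round is irregular with probability at most $9/100^2$.

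From now on, assume these statements and the validation event. If $\Delta_i<\|g\|/\gamma$ for some $i$, then (6) proves the theorem, because $\Delta_i$ never increases. So assume $\|g\|\le\gamma\Delta_i$ for all $i$. By (6), every round is then active.

**Cost of the admitted coordinates.** For $\alpha\in A_R$, (7) gives
$$\frac{\kappa_\alpha R}Q<2\sum_i|c_\alpha(z_i)|^2+\frac{C\kappa_\alpha R}n .$$
For small $\gamma$, the last term is at most half of the left side. Summing over $\alpha\in A_R$ and using $\|c(z_i)\|_2\le C$ gives $\kappa(A_R)\le CQ$.

**Progress.** Let $S^*$ be the set that item 4 assigns to the frequencies of $f^*$. Put $r_i=(f^*-f_i)/\Delta_i$. Then $\|r_i\|\le3$ and $\|c(z_i)-c(r_i)\|_2\le C\gamma$. In a regular round, let
$$\mathcal E_i=\|\hat c^{\,i}1_{D_i}-c(r_i)\|_2^2 .$$
Consider separately the coordinates in $D_i$, those in $S^*\setminus D_i$, and the rest. On the rest, item 4 bounds the energy of $c(r_i)$ by $9\gamma^2$. Therefore
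$$\mathcal E_i\le C\gamma^2+3\sum_{\alpha\in A_R\cup S^*\cup S_{\Lambda_i}}|e^i_\alpha|^2+3\sum_{\alpha\in S^*\setminus A_i}|\hat c^{\,i}_\alpha|^2 .$$
For a fixed $\alpha$, the rounds with $\alpha\notin A_i$ form an initial segment. By the definition of $A_i$, the sum of $|\hat c^{\,i}_\alpha|^2$ over that segment is at most $\kappa_\alpha R/Q$. Together with (7), this gives
$$\sum_{i\text{ regular}}\mathcal E_i\le C\gamma^2R+\frac{C(Q+s)R}n+\frac{3sR}Q\le C\gamma^2R .$$

Hence at least $R/2$ rounds are regular and have $\mathcal E_i\le C\gamma^2$. In such a round, items 1 and 2 give $\|f^*-v_i\|\le C\gamma\Delta_i$. So $\|f^*-f_i^+\|\le C\gamma\Delta_i$, and by the validation event $\|x-f_i^+\|_W\le C\gamma\Delta_i$. Fix $\gamma$ small enough that this is at most $\Delta_i/2$.

All of these rounds accept, so $\Delta_{R+1}\le2^{-R/2}\Delta_1$. The theorem follows from (6) and the choice of $R$. ∎

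### D.3 Interpolation with a Factor $1+\varepsilon$

**Theorem D.2.** Suppose we are given $f_0\in\mathcal F_{k,F}$ with $\|f_0-f^*\|\le C\|g\|+\delta\|f^*\|$. From a fresh batch of size $O(\varepsilon^{-2}k\log(kF/\varepsilon))$, one can find, with probability at least $0.95$, a signal $\hat f\in\mathcal F_{k,F}$ with $\|x-\hat f\|\le(1+\varepsilon)\|g\|+\delta\|f^*\|$.

*Proof.* Apply Lemma 2.1 with $\eta=\varepsilon$, and let $z=x-f_0$. For $t$ drawn from $p$, the variable $z(t)\overline{\tilde\psi_\alpha(t)}/p(t)$ has mean $\beta_\alpha=\langle z,\tilde\psi_\alpha\rangle$ and variance at most $C\kappa_\alpha\|z\|^2$.

Take the median of $O(\log|\mathcal A|)$ means of $O(k/\varepsilon^2)$ samples each, separately for real and imaginary parts. With probability at least $0.95$, this gives estimates with $|\hat\beta_\alpha-\beta_\alpha|\le\varepsilon\sqrt{\kappa_\alpha/k}\,\|z\|$ for all $\alpha$. Define
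$$\Phi(f)=\|f-f_0\|^2-2\operatorname{Re}\sum_\alpha c_\alpha(f-f_0)\overline{\hat\beta_\alpha}.$$
By items 2 and 3, every $f\in\mathcal F_{k,F}$ satisfies
$$\big|\Phi(f)+\|z\|^2-\|x-f\|^2\big|\le C\varepsilon\|z\|\,\|f-f_0\| . \tag{8}$$
In particular, $\Phi(f)\ge\|f-f_0\|^2-C\|z\|\,\|f-f_0\|$. Thus $-C\|z\|^2\le\inf\Phi\le\Phi(f_0)=0$.

Choose $\hat f$ with $\Phi(\hat f)\le(1-\varepsilon)\inf\Phi$. Then $\|\hat f-f_0\|\le C\|z\|$ and $\Phi(\hat f)\le\Phi(f^*)+C\varepsilon\|z\|^2$. Also $\|f^*-f_0\|\le\|z\|+\|g\|$. Applying (8) to $\hat f$ and $f^*$ gives
$$\|x-\hat f\|^2\le\|g\|^2+C\varepsilon(\|z\|^2+\|g\|^2)\le(1+C\varepsilon)\|g\|^2+C\varepsilon\delta^2\|f^*\|^2 .$$
Replacing $\varepsilon$ by $c\varepsilon$ completes the proof. ∎

### D.4 Interpolation in Nearly Linear Time

We reduce to the discrete sparse Fourier transform.

**Theorem D.3 ([HIKP12]).** Let $M$ be a power of two, and let $X\in\mathbb C^M$ have unitary discrete Fourier transform $\hat X$. Given $s\ge1$ and $0<\delta'<1/2$, a randomized algorithm with $O(s\log M\log(M/\delta'))$ queries and running time returns, with probability at least $2/3$, a vector $Z$ with
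$$\|\hat X-Z\|_2\le2\min_{Y\ s\text{-sparse}}\|\hat X-Y\|_2+\delta'\|\hat X\|_2 .$$

High accuracy requires a smoother window than the hat. For a scale $b$ and an integer $r\ge1$, put $a=b/(8r)$. Let $\chi_b$ be the convolution of $1_{[5b/8,13b/8]}$ with $r$ copies of $a^{-1}1_{[-a/2,a/2]}$. Then $0\le\chi_b\le1$, $\chi_b=1$ on $I_b$, $|\chi_b'|\le2/a$, and $\chi_b$ is supported inside $(b/2,2b)$. It is a spline and can be evaluated with $r^{O(1)}$ operations.

**Lemma D.4.** Let $f\in\mathcal F_{k,F}$ and $M=2^r$. There is a sum $P$ of $O(kr)$ terms of the Fourier series of $\chi_bf$ on $[0,2b]$, all with index $|n|<M/2$, such that
$$\|\chi_bf-P\|_{L_2[0,2b]}\le C(F+k^2)\,2^{-r/2}\|f\| .$$

*Proof.* Take $q$ and $K$ from Lemma A.1, for the frequencies of $f$ and the present $a$. Let $f^\circ=f1_{[0,1]}$ and
$$v(t)=\int f^\circ(t+s)K^{*r}(s)\,ds .$$
The kernel $K^{*r}$ is supported on $[-b/8,b/8]$, and $q=1$ at each frequency of $f$. So $v=f$ on the support of $\chi_b$. With the convention $\hat v(\xi)=\int v(t)e^{-i\xi t}dt$, we have $\hat v=q^r\widehat{f^\circ}$.

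Let $B=\{q>1/2\}$. Since $|q'|\le2a$, we have $q\ge1/4$ within distance $1/(8a)$ of $B$. Since $\int q\le2\pi k/a$, any $1/(4a)$-separated subset of $B$ has $O(k)$ points. The $4/a$-neighborhood $B'$ of $B$ is therefore covered by $O(k)$ intervals of length $O(1/a)$. It contains $O(kr)$ of the points $\pi n/b$. Let $P$ keep the terms with $\pi n/b\in B'$ and $|n|<M/2$.

For $\xi\notin B'$, consider
$$\widehat{\chi_bf}(\xi)=\frac1{2\pi}\int\hat\chi_b(\xi-s)\,q(s)^r\,\widehat{f^\circ}(s)\,ds .$$
If $s\notin B$, then $q(s)^r\le2^{-r}$. If $s\in B$, then $|\xi-s|\ge4/a$, and each of the $r$ smoothing factors in $\hat\chi_b(\xi-s)$ has modulus at most $1/2$. The remaining factor is the transform of an indicator of length $b$. Cauchy–Schwarz and Plancherel give $|\widehat{\chi_bf}(\xi)|\le2^{-r}\sqrt b\,\|f\|$. The discarded terms with $|n|<M/2$ thus have total norm at most $\sqrt M\,2^{-r}\|f\|=2^{-r/2}\|f\|$.

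By Lemma A.5, the terms with $|n|\ge M/2$ have total norm at most
$$\frac{2b}{\pi M}\|(\chi_bf)'\|\le C(r+F+k^2)\,2^{-r}\|f\| .\qquad∎$$

*Proof of Theorem 1.9.* Use the $O(L)$ intervals $I_b$ with $b\ge c\delta^2/k^2$, and their mirror images. Output zero elsewhere. By Theorem 1.7, this omits a part of $f^*$ of norm at most $\delta\|f^*\|/2$.

Let $\delta'=c\delta/L$. Choose $r=O(L)$ so that Lemma D.4 gives, at each scale, a polynomial $P_b$ with at most $s=O(kL)$ terms that is within $\delta'\|f^*\|$ of $\chi_bf^*$. Draw $\theta$ uniformly from $[0,2b/M)$ and define
$$X_j=\sqrt{2b/M}\;(\chi_bx)(\theta+2bj/M),\qquad0\le j<M .$$
An entry is computed only when it is queried.

On trigonometric polynomials with indices in $[-M/2,M/2)$, this sampling map is an isometry, and the discrete transform returns their coefficients up to known phases. So $\hat X$ is the $s$-sparse vector corresponding to $P_b$ plus an error. The norm $\nu_b$ of the error satisfies
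$$\mathbb E_\theta\,\nu_b^2=\|\chi_bx-P_b\|_{L_2[0,2b]}^2\le2\|\chi_bg\|^2+2\delta'^2\|f^*\|^2 .$$

Apply Theorem D.3 and keep the $s$ largest entries of the result. Truncation at most doubles the distance to an $s$-sparse vector. With probability at least $2/3$, we obtain a polynomial within $C(\nu_b+\delta'\|f^*\|)$ of $P_b$. Repeat $O(\log(2L))$ times on the same $X$, and keep the answer with the smallest median distance to all the answers. This triples the error bound at most, and it succeeds on all intervals together with probability at least $0.95$. Output the chosen polynomial on $I_b$.

The windows $\chi_b$ have bounded overlap, so $\mathbb E\sum_b\nu_b^2\le C\|g\|^2+CL\delta'^2\|f^*\|^2$. Markov's inequality now gives (1) with probability at least $9/10$. The number of samples is $O(L\log(2L)\cdot sL^2)=O(kL^5)$, and the number of operations is $kL^{O(1)}$. ∎

### D.5 Lower Bound

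*Proof of Theorem 1.6.* Let $M=\lfloor F/(2\pi k)\rfloor$. Divide the frequencies $2\pi,4\pi,\dots,2\pi kM$ into $k$ blocks of size $M$. In each block, choose a uniform frequency and give it a coefficient $\pm k^{-1/2}$ with a uniform sign. This defines a random $f^*$ with $(2M)^k$ equally likely values. It has $\|f^*\|=1$ and $\mathbb E|f^*(t)|^2=1$ for every $t$.

Let $\nu=1/(160A)$ and divide $[0,1]$ into short cells. On each cell, let $x$ be the value of $f^*$ at the left endpoint plus an independent complex Gaussian of variance $\nu^2$. For short enough cells, $g=x-f^*$ has $\mathbb E\|g\|^2\le2\nu^2$. So $\|g\|\le20\nu$ with probability at least $0.99$.

Condition on the algorithm's random choices. Its $m$ samples are at most $m$ uses of a Gaussian channel with input power $1$. Their mutual information with $f^*$ is at most $m\log(1+\nu^{-2})$.

On the other hand, $\|\hat f-f^*\|\le1/4$ with probability more than $1/2$. In that case, the possible signal nearest to $\hat f$ is within $1/2$ of $f^*$. Each block in which two signals differ adds at least $2/k$ to their squared distance, so these two differ in at most $k/8$ blocks. The output thus confines $f^*$ to a list of at most $2^k(2M)^{k/8}$ signals. Fano's inequality gives
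$$m\log(1+\nu^{-2})\ge\frac12\Big(\frac{7k}8\log(2M)-k\log2\Big)-\log2 .$$
For $F\ge Ck$, the right side is $\Omega(k\log(F/k))$. ∎
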